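\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}

\title{Kloosterman sums take both signs in almost all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $\varepsilon>0$, the Kloosterman sum $\Kl(1;n)$ takes both signs in almost all intervals $[x,x+x^{\varepsilon}]$ of moduli. The moduli can be taken square-free with $O(1/\varepsilon)$ prime factors, and the result extends to hyper-Kloosterman sums of every even rank. We also show that $\Kl(1;n)$, $n\le X$, has at least $X\exp(-7\sqrt{\log X\log\log X})$ sign changes, so that the number of sign changes is $X^{1-o(1)}$. The proofs multiply nearby smooth numbers by small integers whose local factors cancel, and then isolate a single prime by differencing. No spectral theory is used.

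\medskip
\noindent\textbf{Keywords} Kloosterman sum; Short interval; Twisted multiplicativity; Almost prime; Equidistribution

\medskip
\noindent\textbf{MSC(2020)} 11L05, 11N25, 11T23
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

For integers $k\ge2$, $m$ and $n\ge1$, put
$$
\Kl_k(m;n)=n^{-(k-1)/2}\sum_{x_1,\dots,x_{k-1}\in(\mathbb Z/n\mathbb Z)^\times}
e\Big(\frac{x_1+\dots+x_{k-1}+m\overline{x_1\cdots x_{k-1}}}{n}\Big),
$$
where $e(x)=e^{2\pi ix}$. These sums are real when $k$ is even, and $\Kl=\Kl_2$ is the classical Kloosterman sum.

For a large prime modulus and varying $m$, their distribution was determined by Katz \cite{K1}. Much less is known when $m$ is fixed and the modulus varies. Fouvry and Michel \cite{FM} showed that each sign of $\Kl(1;n)$ occurs for $\gg X/\log X$ square-free $n\in(X,2X]$ with at most $23$ prime factors. After a long series of improvements, Liu, Matom\"aki--Xi and Hu--Liu--Zhang reached three prime factors; see \cite[\S1.1]{LZ} for the history. Li and Zhong \cite{LZ} obtained both signs on products of exactly three primes, and Xi \cite{Xi} found the order of magnitude of $\sum_{n\le X}|\Kl(1;n)|$.

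These results concern long ranges of moduli, and they allow the sign to stay constant for a very long time. Delete the zero terms from the sequence $\Kl(1;n)$, $n\le X$, and let $Z(X)$ be the number of pairs of consecutive terms with opposite signs. Since the signs are expected to behave randomly, one is led to the following problem.

\begin{problem}\label{prob}
Does $\Kl(1;n)$ take both signs in almost all intervals $[x,x+x^\varepsilon]$, for every $\varepsilon>0$? In particular, is $Z(X)=X^{1-o(1)}$?
\end{problem}

For multiplicative functions, questions of this kind are answered in a much stronger form by Matom\"aki and Radziwi\l\l\ \cite{MR}. Their method needs a Dirichlet series that factorizes, and twisted multiplicativity does not provide one. Kuznetsov \cite{Ku} proved that $\sum_{n\le X}\Kl(1;n)\ll X^{2/3+\varepsilon}$, and the Linnik--Selberg conjecture predicts the exponent $1/2+\varepsilon$. Even the conjectured bound is trivial for intervals shorter than $X^{1/2}$.

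\subsection{Our results}

We answer both questions in Problem \ref{prob} affirmatively.

\begin{theorem}\label{T1}
Fix an even $k\ge2$, an integer $m\ne0$, an integer $R\ge5$ and a real number $\theta>3/(R-1)$. For all $x\in[X,2X]$ outside a set of measure $o(X)$, the interval $[x,x+X^\theta]$ contains integers $n_+$ and $n_-$, each a product of exactly $R$ distinct primes, such that
$$
\Kl_k(m;n_+)>0>\Kl_k(m;n_-).
$$
\end{theorem}

Since $R$ is arbitrary, $\theta$ may be any positive number. Choosing disjoint intervals, we see that $\Kl_k(m;n)$ has $X^{1-o(1)}$ sign changes for $n\le X$. For the classical sums we have an explicit bound.

\begin{theorem}\label{T2}
For all sufficiently large $X$,
$$
Z(X)\ge X\exp\big(-7\sqrt{\log X\log\log X}\,\big).
$$
\end{theorem}

We do not prove the expected bound $Z(X)\gg X$. The obstacle is described in Section \ref{concl}.

\medskip
\textbf{Notations.}

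$\bullet$ The even integer $k$ and the integer $m\neq0$ are fixed, and all constants may depend on them.

$\bullet$ The letters $p$ and $\ell$ denote primes, and $\overline z$ is the inverse of $z$ to the modulus at hand.

$\bullet$ $\E$ is the uniform average over a finite set.

$\bullet$ $|\cdot|$ is the cardinality of a finite set, or the Lebesgue measure of a set of real numbers.

$\bullet$ $\cA(u,y)$ is the set of products of $u$ distinct primes from $(y,10y]$.

\section{Preliminary}

\subsection{Local signs}

For $n\ge1$ and $z\in\mathbb Z$, define
$$
s_n(z)=\begin{cases}\sgn\Kl_k(m\overline z^{\,k};n),&(z,n)=1,\\0,&(z,n)>1,\end{cases}
\qquad \sigma(n)=s_n(1)=\sgn\Kl_k(m;n).
$$
The function $s_n$ has period $n$, and it is even because $k$ is even. The Chinese remainder theorem gives
\begin{equation}\label{twist}
s_{n_1n_2}(z)=s_{n_1}(zn_2)\,s_{n_2}(zn_1)\qquad\text{if }(n_1,n_2)=1.
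\end{equation}
In particular, for square-free $a$,
\begin{equation}\label{split}
s_a(q)=\prod_{p\mid a}s_p(qa/p),\qquad\text{and}\qquad
\sigma(aq)=s_a(q)s_q(a)\ \text{ if }(a,q)=1.
\end{equation}

\subsection{A graph of multipliers}\label{graph}

Let $D\ge2$. Choose $L$ so large that $(L,2L]$ contains $D$ distinct primes $\ell_1,\dots,\ell_D$, and put
$$
\kappa=\ell_1\cdots\ell_D,\qquad d_j=\kappa/\ell_j.
$$
Let $G$ be the graph on $\{0,1,\dots,2\kappa-1\}$ with edges $\{i,i+d_j\}$, where $0\le i<\kappa$ and $1\le j\le D$. It has $2\kappa$ vertices and $\kappa D$ edges. For integers $U,V$ and an edge $f=\{i,i+d_j\}$, write
$$
P_i=U+iV,\qquad \ell(f)=\ell_j,\qquad q_f=\ell_jP_iP_{i+d_j}.
$$
Let $\Omega(Y)$ be the set of pairs $(U,V)$ with $V\ge1$ for which $P_0,\dots,P_{2\kappa-1}$ are all primes in $(Y,2Y]$.

Suppose that $Y>\kappa$, $(U,V)\in\Omega(Y)$ and $i'=i+d_j$. Then $\ell_jP_{i'}-\ell_jP_i=\kappa V$. By \eqref{twist} and evenness, for $f=\{i,i'\}$ we get
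\begin{equation}\label{edge}
s_{q_f}(a)=s_{\ell_j}(aP_iP_{i'})\;s_{P_i}(a\kappa V)\;s_{P_{i'}}(a\kappa V).
\end{equation}
Thus all edges at a vertex $i$ have the same factor modulo $P_i$. Graphs of moduli with this property, built from prime values of linear forms, are used by Li and Zhong \cite[\S2]{LZ}. The graph $G$ is a simple version of their construction.

\subsection{Outline of the proof}

We consider moduli $aq$, where $a\in\cA(u,y)$ and $q$ is bounded by a power of $y$ that does not depend on $u$. We keep several nearby values of $a$ fixed and let $q$ vary. For each $q$, the products $aq$ lie in one short interval.

Nothing is known about the factor $s_q(a)$ in \eqref{split}. However, by \eqref{edge} its large prime factors disappear on multiplying along a cycle of $G$. The other factor $s_a(q)$ has period $a$, which may be far larger than $q$. But it is a product of $u$ functions with periods of size $y$, and differencing removes all of them except one. This leads to two propositions.

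\begin{proposition}\label{P1}
Fix $u\ge2$, $0<\eta<1$ and the graph $G$. There is $c>0$ with the following property. Let $y$ be large and $Y=y^{1+\eta}$. Let $\cC\subset\cA(u,y)$ lie in one residue class modulo $\kappa$, with $|\cC|\ge y^{1/2}$. Then for all but $O(Y^2y^{-c})$ pairs $(U,V)\in\Omega(Y)$, there are fewer than $2\kappa$ edges $f$ for which $a\mapsto\sigma(aq_f)$ is constant on $\cC$. The implied constant does not depend on $\cC$.
\end{proposition}

\begin{proposition}\label{P2}
Let $k=2$ and $m=1$. Let $y$ exceed a suitable absolute constant, and let $u\ge1$ satisfy $32^u\le y$. For any distinct $a,b\in\cA(u,y)$, there is a positive integer $q\le y^5$ with $\sigma(aq)\sigma(bq)=-1$.
\end{proposition}

\section{Some Lemmas}

The first lemma is well known.

\begin{lemma}\label{nonzero}
Let $(z,n)=1$. If $n$ is square-free, then $s_n(z)\ne0$. For $k=2$ and $m=1$, this holds whenever $4\nmid n$.
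\end{lemma}

\begin{proof}
By \eqref{twist} we may assume that $n$ is a prime power. For $n=p$, the unnormalized sum has $(p-1)^{k-1}$ terms, each a $p$-th root of unity. It is therefore congruent to $-1$ modulo the prime $1-e(1/p)$ of $\mathbb Z[e(1/p)]$.

For $n=p^j$ with $p$ odd and $j\ge2$, Sali\'e's evaluation \cite[Chapter 12]{IK} shows that $\Kl(w^2;n)$ is $\pm2\cos(4\pi w/n)$ or $\pm2\sin(4\pi w/n)$ when $p\nmid w$. Neither expression vanishes.
\end{proof}

The next lemma is a variant of the independence of shifted Kloosterman sums; compare \cite{FMRS,FKM}.

\begin{lemma}\label{indep}
For each $J\ge1$ there is $c_J>0$ with the following property. Let $g_1,\dots,g_J\in\F_p[v]$ have degree $1$ or $2$, with simple roots in $\F_p$, and suppose that their sets of roots are pairwise distinct. Then
$$
\E_{v\in\F_p}\prod_{i=1}^Js_p(g_i(v))\ll_J p^{-c_J}.
$$
\end{lemma}

\begin{proof}
We may assume that $p>2k|m|$. By \cite[Theorem 4.1.1 and Chapter 11]{K1}, there is a lisse sheaf $\mathcal K$ on $\mathbb G_m/\F_p$, of rank $k$ and pure of weight $0$, with trace function $z\mapsto-\Kl_k(z;p)$. It is tame at $0$, all its breaks at $\infty$ equal $1/k$, and its geometric and arithmetic monodromy groups are $\mathrm{Sp}_k$.

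Let $W$ be the affine line with the roots of all the $g_i$ removed. Let $\cF_i$ be the pullback of $\mathcal K$ to $W$ by $v\mapsto mg_i(v)^{-k}$. This map is nonconstant and $\mathrm{Sp}_k$ is connected, so both monodromy groups of $\cF_i$ are $\mathrm{Sp}_k$.

Let $i\ne j$. After interchanging them if necessary, there is a root $z$ of $g_i$ with $g_j(z)\ne0$. Then $\cF_j$ is unramified at $z$, so inertia at $z$ acts by scalars on every rank one twist of $\cF_j$. On the other hand, $mg_i^{-k}$ has a pole of order prime to $p$ at $z$. Hence wild inertia at $z$ acts on $\cF_i$ through a nontrivial $p$-subgroup of $\mathrm{Sp}_k$. This action is not scalar, since the only scalars in $\mathrm{Sp}_k$ are $\pm1$. So $\cF_i$ is not geometrically isomorphic to a rank one twist of the self-dual sheaf $\cF_j$. By the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{K2}, both monodromy groups of $\bigoplus_i\cF_i$ equal $\mathrm{Sp}_k^J$.

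Let $\vartheta_v$ be the Frobenius class of $v\in W(\F_p)$ in $K=\mathrm{USp}_k^J$. There are at most $2J+1$ singular points, and all breaks are at most $1$. Deligne's theorem and the Euler--Poincar\'e formula \cite[Chapter 3]{K1} therefore give
$$
\E_{v\in W(\F_p)}\tr\Lambda(\vartheta_v)\ll_J(\dim\Lambda)\,p^{-1/2}
$$
for every nontrivial irreducible representation $\Lambda$ of $K$. A smooth class function $F=\sum_\Lambda b_\Lambda\tr\Lambda$ satisfies $\sum_\Lambda|b_\Lambda|\dim\Lambda\ll\|F\|_{C^B}$ for some $B=B(K)$. It follows that
\begin{equation}\label{smooth}
\E_{v\in W(\F_p)}F(\vartheta_v)=\int_KF+O_J\big(\|F\|_{C^B}\,p^{-1/2}\big).
\end{equation}

Fix a smooth odd function $\chi:\mathbb R\to[-1,1]$ that equals $\sgn$ outside $[-1,1]$. Fix also a smooth $\rho$ with $\mathbf 1_{[-1,1]}\le\rho\le\mathbf 1_{[-2,2]}$. For $0<\Delta<1$ and $(\gamma_1,\dots,\gamma_J)\in K$,
$$
\Big|\prod_i\sgn\tr\gamma_i-\prod_i\chi(\tr\gamma_i/\Delta)\Big|\le2\sum_i\rho(\tr\gamma_i/\Delta).
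$$
The second product has integral $0$, because $-I\in\mathrm{USp}_k$. By Weyl's integration formula, $\tr\gamma_i$ is distributed as $\sum_{l\le k/2}2\cos\alpha_l$, where the angles have a bounded joint density. So the right side has integral $O_J(\Delta^{1/2})$. By \eqref{smooth}, the average in the lemma is $O_J(\Delta^{1/2}+\Delta^{-B}p^{-1/2})$. Take $\Delta=p^{-1/(2B+1)}$.
\end{proof}

We use the $q$-analogue of van der Corput's method, which goes back to Heath-Brown \cite{HB} and Graham--Ringrose \cite{GR}. Irving \cite{Ir} also combined it with sums of products of Kloosterman sums.

\begin{lemma}\label{vdc}
For $0\le l\le r$, let $\psi_l:\mathbb Z\to[-1,1]$ have period $p_l\le P$. Let $H\ge1$ be an integer with $HP\le Y$. Then
$$
\Big|\E_{Y<U\le2Y}\prod_{l=0}^r\psi_l(U)\Big|^{2^r}
\le\E_{\mathbf h}\Big|\E_{U\bmod p_0}\prod_{\omega\in\{0,1\}^r}\psi_0\Big(U+\sum_{l=1}^rh_{l,\omega_l}p_l\Big)\Big|+O_r\Big(\frac{HP}Y\Big),
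$$
where $\mathbf h=(h_{l,0},h_{l,1})_{1\le l\le r}$ runs over $\{1,\dots,H\}^{2r}$.
\end{lemma}

\begin{proof}
For $r=0$, split the range into complete periods. Let $r\ge1$ and $\Psi=\psi_0\cdots\psi_{r-1}$. Shifting $U$ by $hp_r$ shows that the average on the left is
$$
\E_U\,\psi_r(U)\,\E_{h\le H}\Psi(U+hp_r)+O(HP/Y).
$$
By Cauchy's inequality, its square is at most
$$
\E_{h,h'\le H}\big|\E_U\Psi(U+hp_r)\Psi(U+h'p_r)\big|+O(HP/Y).
$$
Raise this to the power $2^{r-1}$ and use H\"older's inequality. The lemma follows by induction, applied to the functions $\psi_l(U+hp_r)\psi_l(U+h'p_r)$ for $l<r$.
\end{proof}

\begin{lemma}\label{GT}
For fixed $\kappa$ and large $Y$, we have $|\Omega(Y)|\gg_\kappa Y^2(\log Y)^{-2\kappa}$.
\end{lemma}

\begin{proof}
The set $\Omega(Y)$ counts arithmetic progressions of $2\kappa$ primes in $(Y,2Y]$. An asymptotic formula of this order is given by Green, Tao and Ziegler \cite{GT1,GT2,GTZ}.
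\end{proof}

\section{Proof of the first Proposition}

In this section constants may depend on $u$, $\eta$ and $G$. The average $\E_{U,V}$ runs over all integers $Y<U\le2Y$ and $1\le V\le Y$. This box contains $\Omega(Y)$. For a cycle $\Gamma$ of $G$, regarded as a set of edges, and for $a\in\cA(u,y)$, put
$$
\Phi_{\Gamma,a}(U,V)=\prod_{f\in\Gamma}s_a(q_f).
$$

\subsection{A correlation estimate}

We claim that there is $c\in(0,1/2]$ such that
\begin{equation}\label{corr}
\E_{U,V}\,\Phi_{\Gamma,a}\Phi_{\Gamma,b}\ll y^{-c}
\end{equation}
for all distinct $a,b\in\cA(u,y)$.

Choose a prime $p_0$ that divides $a$ but not $b$. Let $p_1,\dots,p_r$ be the other primes dividing $ab$, so that $r<2u$. The values of $V$ divisible by $p_0$ contribute $O(1/y)$. Fix any other $V$. By \eqref{split}, $\Phi_{\Gamma,a}\Phi_{\Gamma,b}=\psi_0(U)\cdots\psi_r(U)$, where $|\psi_l|\le1$, $\psi_l$ has period $p_l$, and
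$$
\psi_0(U)=\prod_{f=\{i,i'\}\in\Gamma}s_{p_0}\Big(\frac a{p_0}\,\ell(f)(U+iV)(U+i'V)\Big).
$$
Apply Lemma \ref{vdc} with $P=10y$ and $H=\lfloor y^{\eta/2}\rfloor$. The error term is $O(y^{-\eta/2})$.

Consider the residues
$$
iV+\sum_{l=1}^rh_{l,\omega_l}p_l\pmod{p_0},\qquad0\le i<2\kappa,\quad\omega\in\{0,1\}^r.
$$
Two of them with the same $\omega$ and different $i$ are distinct, because $p_0>2\kappa$ and $p_0\nmid V$. If $\omega_l\ne\omega'_l$, a coincidence between $(i,\omega)$ and $(i',\omega')$ determines $h_{l,0}$ from the other entries of $\mathbf h$, because $H<p_0$. So all these residues are distinct, except for a proportion $O(1/H)$ of the vectors $\mathbf h$.

For every remaining $\mathbf h$, the inner average in Lemma \ref{vdc} involves $2^r|\Gamma|$ quadratic polynomials with simple roots and pairwise distinct sets of roots. Their leading coefficients $\ell(f)a/p_0$ are nonzero modulo $p_0$. By Lemma \ref{indep}, that average is $O(y^{-c'})$ for some $c'>0$. This proves \eqref{corr}.

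\subsection{Excluding cycles}

Expanding the square and using \eqref{corr}, we obtain
$$
\E_{U,V}\big|\E_{a\in\cC}\Phi_{\Gamma,a}(U,V)\big|^2\ll|\cC|^{-1}+y^{-c}\ll y^{-c}.
$$
The graph $G$ has $O(1)$ cycles. Hence all but $O(Y^2y^{-c})$ pairs $(U,V)$ satisfy
\begin{equation}\label{good}
\big|\E_{a\in\cC}\Phi_{\Gamma,a}(U,V)\big|<1\qquad\text{for every cycle }\Gamma.
\end{equation}

Let $(U,V)\in\Omega(Y)$ satisfy \eqref{good}. Since $2L<y$ and $10y<Y$, each $aq_f$ is a product of $u+3$ distinct primes. By Lemma \ref{nonzero}, all the factors in \eqref{split} and \eqref{edge} are then $\pm1$. Every vertex of a cycle $\Gamma$ lies on exactly two of its edges, so
\begin{equation}\label{cycle}
\prod_{f\in\Gamma}\sigma(aq_f)=\Phi_{\Gamma,a}(U,V)\prod_{f\in\Gamma}s_{\ell(f)}\big(aq_f/\ell(f)\big).
\end{equation}
The last product depends on $a$ only modulo $\kappa$, so it is constant on $\cC$.

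Suppose that $\sigma(aq_f)$ is constant on $\cC$ for at least $2\kappa$ edges $f$. As $G$ has $2\kappa$ vertices, these edges contain a cycle $\Gamma$. By \eqref{cycle}, $\Phi_{\Gamma,a}(U,V)$ has the same value $\pm1$ for all $a\in\cC$. This contradicts \eqref{good}, and Proposition \ref{P1} follows. \qed

\section{Proof of the second Proposition}

Here $u$ may grow with $y$, so we difference an exact identity instead of an average. Suppose, for a contradiction, that
\begin{equation}\label{hyp}
\sigma(aq)\sigma(bq)\ge0\qquad\text{for all }1\le q\le y^5.
\end{equation}

\subsection{A three-term relation}

Call a positive integer $v$ \emph{admissible} if
$$
v\equiv1\pmod 4,\qquad v+1\le y^{5/2},\qquad(v(v+1),ab)=1.
$$
For such $v$, \eqref{twist} and evenness give
$$
s_{v(v+1)}(a)=s_v(a(v+1))\,s_{v+1}(av)=s_v(a)\,s_{v+1}(a).
$$
None of $v$, $v+1$, $v(v+1)$ is divisible by $4$, so these signs are nonzero by Lemma \ref{nonzero}. Hence \eqref{split} yields
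$$
\sigma(av)\,\sigma(a(v+1))\,\sigma(av(v+1))=\prod_{p\mid a}\varphi_{p,a/p}(v)=\pm1,
$$
where
$$
\varphi_{p,z}(v)=s_p(zv)\,s_p(z(v+1))\,s_p(zv(v+1)).
$$
The same holds for $b$. By \eqref{hyp},
\begin{equation}\label{rel}
\prod_{p\mid a}\varphi_{p,a/p}(v)\prod_{p\mid b}\varphi_{p,b/p}(v)=1\qquad\text{for every admissible }v.
\end{equation}

\subsection{Isolating one prime}

Choose $p_0\mid a$ with $p_0\nmid b$, and write $\varphi=\varphi_{p_0,a/p_0}$. Let $r$ be the power of $2$ with $2u\le r<4u$. Then $r\ll\log y$ and $2^r\le y^{4/5}$. List all the other prime factors of $ab$ as $p_1,\dots,p_r$, with repetitions as necessary. Choose $h_j$ with
$$
h_j\equiv0\pmod{4p_j},\qquad h_j\equiv1\pmod{p_0},\qquad0<h_j\le400y^2.
$$
For $S\subset\{1,\dots,r\}$, put $h_S=\sum_{j\in S}h_j$.

The six polynomials occurring in $\varphi(v)\varphi(v+r)$ have pairwise distinct sets of roots, since $2\le r\le p_0-2$. By Lemma \ref{indep} with $J=6$, this product equals $-1$ for $(1/2+o(1))p_0$ residues $v$. So there is a residue $v_0$ modulo $p_0$ with
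\begin{equation}\label{v0}
\varphi(v_0)\varphi(v_0+r)=-1,\qquad p_0\nmid v_0+i\quad(0\le i\le r+1).
\end{equation}

Consider the first $\lfloor y\rfloor$ positive integers $v$ with $v\equiv v_0\pmod{p_0}$ and $v\equiv1\pmod4$. They are at most $40y^2$, and they are distinct modulo each $p_j$. So at most $2r2^r<\lfloor y\rfloor$ of them satisfy $p_j\mid(v+h_S)(v+h_S+1)$ for some $j$ and $S$. Fix one of the others. Since
$$
v+h_S+1\le41y^2+400ry^2\le y^{5/2},
$$
every $v+h_S$ is admissible.

Multiply the relations \eqref{rel} at the $2^r$ points $v+h_S$. A factor of period $p_j$ has the same value at $S$ and at $S\cup\{j\}$, so it cancels. What remains is
$$
1=\prod_S\varphi(v_0+|S|)=\prod_{i=0}^r\varphi(v_0+i)^{\binom ri}=\varphi(v_0)\varphi(v_0+r),
$$
because $\binom ri$ is even for $0<i<r$. This contradicts \eqref{v0} and proves Proposition \ref{P2}. \qed

\section{Proof of the Theorems}

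\subsection{Proof of Theorem \ref{T1}}

Let $\cB$ be the set of $x\in[X,2X]$ for which the conclusion fails. Put $u=R-3\ge2$. Since $\theta>3/(u+2)$, we can fix $\eta\in(0,1)$ with
\begin{equation}\label{eta}
\frac{3+2\eta}{u+2+2\eta}<\theta.
\end{equation}
Fix $D\ge2$, and take $L$, $\kappa$ and $G$ as in Section \ref{graph}. Define $y$, $Y$, $N$ and $\delta$ by
$$
X=16Ly^{u+2+2\eta},\qquad Y=y^{1+\eta},\qquad N=2y^u,\qquad\delta=y^{1-u}.
$$

For $(U,V)\in\Omega(Y)$ and any edge $f$, we have $LY^2<q_f\le8LY^2=X/N$. Hence $x/q_f\in[N,16N]$ for all $x\in[X,2X]$, and
$$
|\cB|=q_f\int_N^{16N}\mathbf 1_\cB(q_ft)\,dt\le\frac XN\int_N^{16N}\mathbf 1_\cB(q_ft)\,dt.
$$
Averaging over $(U,V)$ and $f$ gives
\begin{equation}\label{avg}
\frac{|\cB|}X\le\frac1N\int_N^{16N}\E_{(U,V)\in\Omega(Y)}\,\E_f\,\mathbf 1_\cB(q_ft)\,dt.
\end{equation}

Apply Lemma \ref{short} of the Appendix and the pigeonhole principle. For all $t\in[N,16N]$ outside a set of measure $o(N)$, there is a set
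$$
\cC_t\subset\cA(u,y)\cap[t,te^\delta],\qquad|\cC_t|\ge y^{1/2},
$$
that lies in one residue class modulo $\kappa$. Fix such a $t$, and suppose that $x=q_ft\in\cB$. The integers $aq_f$ with $a\in\cC_t$ are products of $R$ distinct primes, and they lie in $[x,xe^\delta]$. By \eqref{eta},
$$
x(e^\delta-1)\ll_L y^{3+2\eta}=o(X^\theta).
$$
The signs $\sigma(aq_f)$ are nonzero, so by the definition of $\cB$ they are all equal.

Proposition \ref{P1} now shows that $\E_f\mathbf 1_\cB(q_ft)<2/D$ for all but $O(Y^2y^{-c})$ pairs $(U,V)\in\Omega(Y)$. By Lemma \ref{GT}, the exceptional pairs form a proportion $o(1)$ of $\Omega(Y)$, uniformly in $t$. Inserting this in \eqref{avg}, we find that
$$
\limsup_{X\to\infty}\frac{|\cB|}X\le\frac{30}D.
$$
The set $\cB$ does not depend on $D$, and $D$ is arbitrary. Hence $|\cB|=o(X)$. \qed

\subsection{Proof of Theorem \ref{T2}}

Put $\mathcal L=\sqrt{\log X\log\log X}$ and $u=\lfloor3\sqrt{\log X/\log\log X}\rfloor$. Define $y$ by $(10y)^uy^5=X$. Then $\log y=(1/3+o(1))\mathcal L$, so $32^u\le y$ for large $X$.

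List the elements of $\cA(u,y)$ as $a_1<\dots<a_M$. There are at least $y/\log y$ primes in $(y,10y]$, and $u\log y\le\log X$. Therefore
$$
M\ge\Big(\frac y{u\log y}\Big)^u\ge\frac X{y^5(10\log X)^u}.
$$
By Proposition \ref{P2}, for each $i<M$ there is $q\le y^5$ with $\sigma(a_iq)\sigma(a_{i+1}q)=-1$. A single $q$ serves at least $(M-1)/y^5$ indices $i$. The corresponding intervals $[a_iq,a_{i+1}q]$ lie in $[1,X]$ and have disjoint interiors, and each contains a sign change. Thus
$$
Z(X)\ge\frac X{2y^{10}(10\log X)^u}=X\exp\Big(-\Big(\frac{10}3+3+o(1)\Big)\mathcal L\Big),
$$
which exceeds $Xe^{-7\mathcal L}$ for large $X$. \qed

\section{Conclusion}\label{concl}

In both proofs the size of the multiplier is governed by the largest prime factor of $a$, and not by $a$ itself. This is why more prime factors give shorter intervals. Two questions remain out of reach of the method.

\medskip
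\textbf{Question 1: a positive proportion of sign changes.} Is $Z(X)\gg X$? Differencing needs multipliers larger than every prime factor of $a$. Restricting to $y$-smooth $a$ costs a factor of about $u^u$, and passing to the multiples of one $q$ costs a power of $y$. Theorem \ref{T2} balances these two losses.

\medskip
\textbf{Question 2: every short interval.} Does $[x,x+x^\varepsilon]$ contain both signs for every large $x$? The edges of a cycle in \eqref{cycle} belong to different intervals. We learn that one of these intervals contains both signs, but not which one.

\appendix
\section{}

The following lemma is proved by a standard Dirichlet polynomial argument, in which one short factor is bounded pointwise; compare \cite{MR2}.

\begin{lemma}\label{short}
Fix $u\ge2$ and put $\delta=y^{1-u}$. For all $t\in[2y^u,32y^u]$ outside a set of measure $o(y^u)$, the interval $[t,te^\delta]$ contains $\gg_u y/(\log y)^u$ elements of $\cA(u,y)$.
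\end{lemma}

\begin{proof}
Let $\mu$ be the measure with mass $(\log p)/p$ at $\log(p/y)$ for each prime $p\in(y,10y]$. Let $\nu$ be Lebesgue measure on $[0,\log10]$. Both have total mass $O(1)$. Perron's formula and the Vinogradov--Korobov zero-free region \cite[Chapter 8]{IK} give
$$
\sum_{y<p\le10y}\frac{\log p}{p^{1+i\tau}}=\int_y^{10y}\frac{dz}{z^{1+i\tau}}+O_u\big((\log y)^{-u}\big)\qquad(|\tau|\le y^u).
$$
In terms of Fourier transforms, this says that
\begin{equation}\label{VK}
\widehat\mu(\tau)-\widehat\nu(\tau)\ll(\log y)^{-u}\qquad(|\tau|\le y^u).
\end{equation}

Put $F=|\widehat\mu|^{2u-2}+|\widehat\nu|^{2u-2}$. Up to a factor of modulus one, $\widehat\mu^{\,u-1}$ is a Dirichlet polynomial of length $O(1/\delta)$. The sum of the squares of its coefficients is $O(\delta(\log y)^{u-1})$. The mean value theorem \cite[Theorem 9.1]{IK} and the bound $\widehat\nu(\tau)\ll(1+|\tau|)^{-1}$ give
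\begin{equation}\label{MV}
\int_{-T}^TF(\tau)\,d\tau\ll(1+\delta T)(\log y)^{u-1}.
\end{equation}

For a finite measure $\lambda$, write $\lambda_\delta(w)=\delta^{-1}\lambda([w,w+\delta])$. By Plancherel's theorem,
$$
\int_{\mathbb R}\big|(\mu^{*u})_\delta-(\nu^{*u})_\delta\big|^2dw
\ll\int_{\mathbb R}|\widehat\mu-\widehat\nu|^2\,F(\tau)\min\big(1,(\delta\tau)^{-2}\big)\,d\tau.
$$
Decompose the last integral dyadically. By \eqref{VK} and \eqref{MV}, the range $|\tau|\le y^u$ contributes $O((\log y)^{-u-1})$. By \eqref{MV} alone, the remaining range contributes $O((\log y)^{u-1}/y)$. So the left side is $o(1)$.

The measure $\nu^{*u}$ has a continuous density that is positive on $(0,u\log10)$, and this interval contains $I=[\log2,\log32]$. Hence $(\mu^{*u})_\delta(w)\gg1$ for all $w\in I$ outside a set of measure $o(1)$.

Let $\lambda$ be the part of $\mu^{*u}$ that comes from tuples with a repeated prime. Then
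$$
\int_{\mathbb R}\lambda_\delta\,dw\ll\sum_{p>y}\frac{(\log p)^2}{p^2}=o(1).
$$
So $(\mu^{*u}-\lambda)([w,w+\delta])\gg\delta$ for all $w\in I$ outside a set of measure $o(1)$. The measure $\mu^{*u}-\lambda$ is supported on the points $\log(a/y^u)$ with $a\in\cA(u,y)$, and each of these has mass $O((\log y/y)^u)$. The lemma follows on putting $t=y^ue^w$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{A study in sums of products}, Philos. Trans. Roy. Soc. A \textbf{373} (2015), 20140309.

\bibitem{FM} \'E. Fouvry and Ph. Michel, \emph{Sur le changement de signe des sommes de Kloosterman}, Ann. of Math. \textbf{165} (2007), 675--715.

\bibitem{FMRS} \'E. Fouvry, Ph. Michel, J. Rivat and A. S\'ark\"ozy, \emph{On the pseudorandomness of the signs of Kloosterman sums}, J. Aust. Math. Soc. \textbf{77} (2004), 425--436.

\bibitem{GR} S. W. Graham and C. J. Ringrose, \emph{Lower bounds for least quadratic nonresidues}, in Analytic Number Theory, Progr. Math. 85, Birkh\"auser, 1990, 269--309.

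\bibitem{GT1} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{GT2} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. \textbf{175} (2012), 541--566.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

\bibitem{Ir} A. J. Irving, \emph{The divisor function in arithmetic progressions to smooth moduli}, Int. Math. Res. Not. (2015), 6675--6698.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{K1} N. M. Katz, \emph{Gauss Sums, Kloosterman Sums, and Monodromy Groups}, Ann. of Math. Stud. 116, Princeton Univ. Press, 1988.

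\bibitem{K2} N. M. Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem{Ku} N. V. Kuznetsov, \emph{The Petersson conjecture for cusp forms of weight zero and the Linnik conjecture. Sums of Kloosterman sums}, Mat. Sb. \textbf{111} (1980), 334--383.

\bibitem{LZ} H. Li and M. Zhong, \emph{A weighted first moment of Kloosterman sums over products of three distinct primes}, arXiv:2612.43500.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. \textbf{183} (2016), 1015--1056.

\bibitem{MR2} K. Matom\"aki and M. Radziwi\l\l, \emph{A note on the Liouville function in short intervals}, arXiv:1502.02374.

\bibitem{Xi} P. Xi, \emph{Horizontal moments of Kloosterman sums and a density version of sieves}, arXiv:2610.11083.

\end{thebibliography}

\end{document}
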